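\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
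\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\kk}{\kappa}
\newcommand{\ta}{\theta}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\uu}{\mathbf{u}}

\begin{document}
\baselineskip=14pt

\title[Energy cascade for KdV with white noise dispersion]
{Energy cascade and sharp growth of Sobolev norms for the
Korteweg-de Vries equation with white noise dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth in time of solutions to the Korteweg-de Vries
(KdV) equation on the circle when its dispersion coefficient is perturbed
by a white noise of any positive strength. For every mean-zero initial
datum in $L^2(\T)$, the whole $L^2$-mass moves to frequencies of size
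$t^{1/4}$. In particular, there is no nontrivial invariant probability
measure on $L^2(\T)$. For every smooth non-constant datum we prove that,
almost surely, $\|u(t)\|_{H^s}=t^{s/4+o(1)}$ as $t\to\infty$ for all
$s>0$. No smallness or genericity is assumed. Without the noise, every
solution is almost periodic in time and has bounded Sobolev norms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of the modulated KdV equation
on the circle $\T=\R/(2\pi\Z)$:
\begin{equation}\label{kdv}
\begin{cases}
\dt u+\dx^3u\cdot\dt w=\dx u^2,\\
u|_{t=0}=u_0.
\end{cases}
\end{equation}
The unknown $u$ is real-valued, and the modulation is
\begin{equation}\label{w}
w(t)=\beta t+\s W(t),\qquad \beta\in\R,\quad \s>0,
\end{equation}
where $W$ is a standard Brownian motion. The choice $\beta=0$ is called
white noise dispersion. The choice $\beta=1$, $\s\ll1$ is a small random
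perturbation of the classical KdV equation. A Galilean transformation
removes the spatial mean of $u$, so we work with mean-zero functions
throughout.

The equation \eqref{kdv} has neither forcing nor damping. It conserves
the $L^2$-norm, and its linear propagator $U^w(t)=e^{-w(t)\dx^3}$
preserves the modulus of each Fourier coefficient. Any transfer between
frequencies is therefore a nonlinear effect.

\subsection{Background: well-posedness and growth of Sobolev norms}

The mathematical study of white noise dispersion goes back to de Bouard,
Debussche, and Tsutsumi \cite{BD,DT}. A pathwise theory was developed in
\cite{CG,CGLLO}. There, \eqref{kdv} is written in terms of
$\uu(t)=U^w(t)^{-1}u(t)$ as
\begin{equation}\label{mild}
\uu(t)=u_0+\int_0^tU^w(t')^{-1}\dx\big((U^w(t')\uu(t'))^2\big)\,dt',
\end{equation}
and the integral is constructed as a nonlinear Young integral under the
following condition from \cite{CaG}.

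\begin{definition}\label{DEF:irr}
A continuous path $w$ is \emph{$(\rho,\gamma)$-irregular on $\R_+$} if,
for each $T>0$,
\[
\Big|\int_r^te^{iaw(t')}dt'\Big|\le C_T(1+|a|)^{-\rho}|t-r|^\gamma
\quad\text{for all }a\in\R\text{ and }0\le r<t\le T.
\]
\end{definition}

We need only the following special case of the results of Chouk,
Gubinelli, Li, Li, and Oh.

\begin{theorem}[{\cite[Theorem 1.3, Proposition 6.1]{CGLLO}}]\label{THM:old}
Let $\frac34<\rho<1$ and $\frac12<\gamma<1$, and let $w$ be
$(\rho,\gamma)$-irregular on $\R_+$. Then \eqref{kdv} is globally
well-posed in $H^s(\T)$ for every $s\ge-\frac14$, with uniqueness in the
class $\uu\in C^\gamma_{\rm loc}(\R_+;H^s(\T))$. If $s\ge0$, the
$L^2$-norm is conserved.
\end{theorem}

By \cite{CaG}, for each $\rho<1$ there is $\gamma\in(\frac12,1)$ such
that $W$ is almost surely $(\rho,\gamma)$-irregular on $\R_+$. The
Cameron-Martin theorem gives the same for \eqref{w}, so Theorem
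\ref{THM:old} applies.

The global theory was extended to arbitrarily negative $s$, for
sufficiently irregular $w$, by Greco, Gubinelli, Liu, and Oh
\cite{GGLO}. Arthur, Greco, and Tsugawa \cite{AGT} treated the modulated
Majda-Biello system
\begin{equation}\label{MB}
\dt u+\dx^3u\cdot\dt w=\tfrac12\dx v^2,\qquad
\dt v+\alpha\dx^3v\cdot\dt w=\dx(uv)
\end{equation}
under a Diophantine condition on $\alpha$. These works show that an
irregular modulation improves the Cauchy theory. They leave open how the
global solutions behave. For $w(t)=t$, the equation \eqref{kdv} is
integrable and all its solutions are almost periodic in time \cite{KT}.

Whether a conservative dispersive equation on a torus sends energy to
high frequencies is a central question of weak turbulence. Bourgain
\cite{Bo00} phrased it in terms of the growth of Sobolev norms. For
deterministic nonlinear equations, large or unbounded growth has been
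obtained for special or Baire-generic data; see, for example,
\cite{Ku,CKSTT10,HPTV,GG,Chen}. In the random setting, the closest result
is due to Erdo\u{g}an, Killip, and Schlag \cite{EKS}. They found the rate
$t^{s/4}$, in mean square, for a \emph{linear} Schr\"odinger equation
with a small Markovian potential; see also \cite{HSS}. Duca and Nersesyan
\cite{DN} used controllability to prove almost sure unboundedness, without
a rate, for nonlinear Schr\"odinger equations with a random potential.
Noises that act only on the Fourier phases also appear in the derivation
of wave kinetic equations in weakly nonlinear limits \cite{Faou,ST}.

\subsection{Main results: energy cascade for all initial data}

Our main result identifies the active frequency scale of every solution.

\begin{theorem}\label{THM:main}
Let $\beta\in\R$ and $\s>0$, and let $u$ be the solution to \eqref{kdv}
with $w$ as in \eqref{w} and mean-zero datum $u_0\ne0$.

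\smallskip\noindent
\textup{(i) (energy cascade).} If $u_0\in L^2(\T)$, then
\begin{equation}\label{casc}
\lim_{A\to\infty}\ \liminf_{t\to\infty}\
\E\sum_{A^{-1}t^{1/4}\le|n|\le At^{1/4}}|\ft u(t,n)|^2=\|u_0\|_{L^2}^2.
\end{equation}
In particular, $\E\|u(t)\|_{H^s}^2\to0$ for every $s<0$, and $\delta_0$
is the only invariant probability measure on the mean-zero functions in
$L^2(\T)$.

\smallskip\noindent
\textup{(ii) (growth in mean square).} If $s>0$ and $u_0\in H^s(\T)$,
then there is $C\ge1$ such that
\[
C^{-1}t^{s/2}\le\E\|u(t)\|_{H^s}^2\le Ct^{s/2}\qquad\text{for all }t\ge1.
\]
If $u_0\in H^2(\T)$, then
\begin{equation}\label{H2law}
\frac{10}{3\s^2}\|u_0\|_{L^2}^4
\le\liminf_{t\to\infty}\frac{\E\|\dx^2u(t)\|_{L^2}^2}{t}
\le\limsup_{t\to\infty}\frac{\E\|\dx^2u(t)\|_{L^2}^2}{t}
\le\frac{40}{9\s^2}\|u_0\|_{L^2}^4.
\end{equation}

\smallskip\noindent
\textup{(iii) (almost sure growth).} Let $s_0>2$ and
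$u_0\in H^{s_0}(\T)$. There is $A=A(s_0)$ such that, almost surely, for
all sufficiently large $t$ and all $0<s\le s_0$,
\[
t^{s/4}(\log t)^{-A}\le\|u(t)\|_{H^s}\le t^{s/4}\log t.
\]
\end{theorem}

Here $\T$ carries the normalized Lebesgue measure. Thus an arbitrarily
weak noise in the dispersion destroys every cnoidal wave and every
invariant torus of KdV. We are not aware of an earlier theorem that gives
the exact growth exponent of the Sobolev norms for all nontrivial smooth
data of a nonlinear dispersive equation on a torus.

\begin{remark}
The proof has three steps.

\smallskip\noindent
(a) Two normal form corrections reduce the drift of a weighted energy
$\sum\phi(n)|\ft u(n)|^2$ to a quadratic form in the variables
$|\ft u(n)|^2$, up to an error of lower order. The kernel of this form is
a \emph{positive} average of $(\xi\phi)^{(5)}$ (Lemma \ref{LEM:K}). For
$\phi=\xi^4$ the form is comparable to the conserved quantity
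$\|u\|_{L^2}^4$. This explains the scale $t^{1/4}$.

\smallskip\noindent
(b) The error in (a) is not small. However, it vanishes as
$u\rightharpoonup0$, so it is negligible on long time intervals once
nontrivial invariant measures are excluded. We show that an invariant
measure must be carried by a bounded subset of $H^2$, and that this is
incompatible with shock formation for the Burgers equation.

\smallskip\noindent
(c) Our bound on the fluctuations of $\|u(t)\|_{H^2}^2$ has the same
order as the mean, so Part (iii) depends on numerical constants. Lemma
\ref{LEM:var} shows that the ratio of drift to variance is at least that
of a squared Bessel process of dimension $\frac{72}{35}$. Since this
number exceeds $2$, we obtain transience.

\smallskip
Several tools are borrowed. The corrections in (a) combine the modified
energies and normal forms of \cite{CKSTT03,BIT} with the perturbed test
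functions of \cite{PSV}. The scheme in (b), where one first proves decay
and then excludes it, is modeled on the Froese-Herbst argument for
embedded eigenvalues \cite{FH}. The use of a dispersionless limit and of
the support of the noise is in the spirit of \cite{Ku,DN}. Step (c)
follows Lamperti's criterion for transience \cite{La}.
\end{remark}

\begin{remark}
When $\alpha=1$, the pair $(u,\pm\sqrt2u)$ solves \eqref{MB} whenever $u$
solves \eqref{kdv}. Theorem \ref{THM:main} thus also describes these
solutions of the Majda-Biello system. We make no claim for
$\alpha\ne1$, where the resonances are different, or for non-Markovian
modulations. We also leave open whether the two limits in \eqref{H2law}
coincide.
\end{remark}

\section{Preliminaries}

We write $X\les Y$ if $X\le CY$, and $X\sim Y$ if $X\les Y\les X$.
Constants may depend on $\beta$, $\s$, the Sobolev index, the
$L^2$-radius $R$, and the doubling constant $D$ introduced below. Other
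dependences are stated.

\subsection{Function spaces and the Markov property}

Let $\Z^*=\Z\setminus\{0\}$. We denote by $H^s$ the space of real
mean-zero distributions with finite norm
$\|u\|_{H^s}^2=\sum_{n\in\Z^*}|n|^{2s}|\ft u(n)|^2$, and set $L^2=H^0$.
For an even function $\phi$, put
\[
e_n=e_n(u)=|\ft u(n)|^2,\qquad E_\phi(u)=\sum_{n\in\Z^*}\phi(n)e_n.
\]
The projections onto $\{|n|\le N\}$ and $\{|n|>N\}$ are $\bP_{\le N}$ and
$\bP_{>N}$. We fix a smooth even function $\chi$, non-increasing on
$\R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

The ball $B_R=\{\|u\|_{L^2}\le R\}$ is a compact metric space for the
$H^{-1/4}$-distance, and it has the same Borel sets as for the
$L^2$-distance. The solution $u(t)$ is a measurable function of $u_0$ and
$w|_{[0,t]}$, and it is continuous in $(t,u_0)$ by Theorem
\ref{THM:old}. By uniqueness and the independence of the increments of
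$w$, it follows that $u$ is a continuous Feller process on $B_R$. In
particular, it has the strong Markov property. We write
$P_tF(u_0)=\E F(u(t))$.

\subsection{Multilinear forms and It\^o's formula}

Let $\Gamma_k=\{\bar n\in(\Z^*)^k:n_1+\dots+n_k=0\}$. For
$\bar n\in\Gamma_k$, let $n_{\max}$ and $n_{\min}$ be the largest and the
smallest of the $|n_j|$, and let $\Om_k=n_1^3+\dots+n_k^3$. Then
\begin{equation}\label{Om}
\Om_3=3n_1n_2n_3,\qquad \Om_4=3(n_1+n_2)(n_1+n_3)(n_1+n_4).
\end{equation}
For a symbol $m$ on $\Gamma_k$, define the functionals
\[
\Ld_k(m)=\sum_{\Gamma_k}m(\bar n)\prod_{j=1}^k\ft u(n_j),\qquad
\cN\Ld_k(m)=\sum_{j=1}^k\sum_{\Gamma_k}m(\bar n)\,in_j\,\ft{u^2}(n_j)
\prod_{l\ne j}\ft u(n_l).
\]
For $u_0\in H^2$, the integral in \eqref{mild} is an ordinary Riemann
integral in $H^1$, and $\ft u(t,n)=e^{in^3w(t)}\ft\uu(t,n)$. We apply
It\^o's formula to $e^{i\Om_kw(t)}$. For smooth $u_0$ and polynomially
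bounded $m$, this gives
\begin{equation}\label{ito}
d\Ld_k(m)=\big[\cN\Ld_k(m)-\Ld_k(\ld(\Om_k)m)\big]dt
+\s\Ld_k(i\Om_km)\,dW,
\end{equation}
where
\[
\ld(\Om)=\tfrac{\s^2}2\Om^2-i\beta\Om.
\]
For $\Om\in\Z^*$ we have
\begin{equation}\label{ld}
|\ld(\Om)|\ge\tfrac{\s^2}2\Om^2,\qquad
\frac{\Om^2}{\ld(\Om)}=\frac2{\s^2}+O(|\Om|^{-1}).
\end{equation}

\subsection{Auxiliary estimates}

We parametrize a weight $\phi$ by the fifth derivative of
$\xi\phi(\xi)$.

\begin{definition}\label{DEF:prof}
A \emph{profile} is an even continuous function $\kk:\R\to\R$. Its
\emph{weight} is
\begin{equation}\label{weight}
\phi(\xi)=5\xi^4\int_0^1(1-r)^4\kk(r\xi)\,dr.
\end{equation}
Equivalently, $f(\xi)=\xi\phi(\xi)$ is determined by $f^{(5)}=120\kk$ and
$f(\xi)=O(|\xi|^5)$ as $\xi\to0$.

A \emph{majorant} is a profile $\om$ that is positive and non-decreasing
on $(0,\infty)$ and satisfies $\om(2\xi)\le D\om(\xi)$ for some constant
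$D$. We then set $\wt\om(n)=|n|^{-1/2}\om(n)$.
\end{definition}

For example, $\kk=1$ has weight $\xi^4$. Given a profile, define an even
symmetric symbol on $\Gamma_3$ by
\[
g(\bar n)=\frac{f(n_1)+f(n_2)+f(n_3)}{n_1n_2n_3}.
\]
Define also a symmetric kernel on the positive integers by
\begin{equation}\label{K}
K(a,b)=\frac{g(a,b,-a-b)-g(a,-b,b-a)}{10ab}\quad(a\ne b),\qquad
K(a,a)=\frac{g(a,a,-2a)}{20a^2}.
\end{equation}

\begin{lemma}\label{LEM:K}
\textup{(i)} If $|\kk|\le\om$ for a majorant $\om$, then
$|g(\bar n)|\le30n_{\max}^2\om(n_{\max})$.

\smallskip\noindent
\textup{(ii)} For $a\ge b\ge1$ there is a positive measure $\nu_{a,b}$ on
$[-a-b,a+b]$, independent of $\kk$, such that
$K(a,b)=\int\kk\,d\nu_{a,b}$. Its density is at most $2/a$. Its mass is
$1$ if $a>b$, and $\frac34$ if $a=b$.

\smallskip\noindent
\textup{(iii)} If $\kk=\om$ is a majorant, then
$K(a,b)\sim\om(\max(a,b))$.
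\end{lemma}

\begin{proof}
Let $I=[-\frac12,\frac12]^3$. Since $f$ is odd and $n_1+n_2+n_3=0$, three
integrations give
\begin{equation}\label{gav}
\int_If'''(\ta\cdot\bar n)\,d\ta
=\frac1{n_1n_2n_3}\sum_{\iota\in\{\pm1\}^3}\iota_1\iota_2\iota_3
f\Big(\frac{\iota\cdot\bar n}2\Big)=2g(\bar n).
\end{equation}
As $|\ta\cdot\bar n|\le n_{\max}$ and $|f'''(\xi)|\le60\xi^2\om(\xi)$, we
obtain (i).

Let $a>b$ and $G(r)=\int_If'''(\ta_1a+\ta_2b+\ta_3r)\,d\ta$. By
\eqref{gav}, $20abK(a,b)=G(a+b)-G(a-b)$. We compute $G'$ and integrate by
parts in $\ta_3$ to find
\[
K(a,b)=\frac3{ab}\int_{a-b}^{a+b}r\int_I\Big(\frac14-\ta_3^2\Big)
\kk(\ta_1a+\ta_2b+\ta_3r)\,d\ta\,dr.
\]
This is an average of $\kk$ of total mass
$\frac3{ab}\cdot2ab\cdot\frac16=1$. The integration in $\ta_1$ shows that
its density is at most $1/a$. On the diagonal, Taylor's formula gives
\[
K(a,a)=\frac{f(2a)-2f(a)}{40a^5}
=\frac1{8a^5}\int_0^{2a}\big[(2a-\xi)^4-2(a-\xi)_+^4\big]\kk(\xi)\,d\xi.
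\]
Here the density lies between $0$ and $2/a$, and the mass is $\frac34$.
This proves (ii).

By (ii), $\nu_{a,b}$ gives mass at least $\frac14$ to
$\{|\xi|\ge a/8\}$. Hence $\frac14\om(a/8)\le K(a,b)\le\om(2a)$ when
$\kk=\om$, which proves (iii).
\end{proof}

\begin{lemma}\label{LEM:multi}
Let $\om$ be a majorant and $u\in B_R$.

\smallskip\noindent
\textup{(i)} If $|m|\le\om(n_{\max})/n_{\min}$ on $\Gamma_3$, then
$|\Ld_3(m)|\les E_\om$.

\smallskip\noindent
\textup{(ii)} If $\bar n\in\Gamma_4$ and $\Om_4\ne0$, then
$|\Om_4|\ge n_{\max}^2/(3n_{\min})$.

\smallskip\noindent
\textup{(iii)} Suppose that $m$ vanishes on $\{\Om_4=0\}$ and that
$|m|\le\om(n_{\max})/(n_{\max}|\Om_4|)$ elsewhere on $\Gamma_4$. Then
\[
|\Ld_4(m)|\les E_\om,\qquad|\cN\Ld_4(m)|\les(E_\om E_{\wt\om})^{1/2}.
\]
These bounds hold with absolute values inside the sums.
\end{lemma}

\begin{proof}
(i) Two of the frequencies are at least $n_{\max}/2$ in modulus. We
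distribute $\om(n_{\max})$ between them and apply Young's inequality,
using $\sum|\ft u(n)|/|n|\les R$ for the third factor.

(ii) Let $d_1\ge d_2\ge d_3\ge1$ be the moduli of the three factors of
$\Om_4/3$ in \eqref{Om}. Each $2n_j$ has the form
$\pm d_1\pm d_2\pm d_3$. Hence
\begin{equation}\label{d1}
\tfrac23n_{\max}\le d_1\le2n_{\min}+2d_2\le4n_{\min}d_2.
\end{equation}
It follows that
$|\Om_4|n_{\min}\ge3d_1d_2n_{\min}\ge\frac34d_1^2\ge\frac13n_{\max}^2$.

(iii) Consider the shell $M\le n_{\max}<2M$, where $M$ is dyadic. The
three factors in \eqref{Om} determine $\bar n$. By \eqref{d1}, the sum of
$|\Om_4|^{-2}$ over the non-resonant part of the shell is therefore
$O(M^{-1})$. Thus
\[
\|m\|_{\ell^2(\text{shell})}\les M^{-3/2}\om(M).
\]
Let $x_M^2=\sum_{M/3\le|n|<2M}e_n$ and $y_M^2=\sum_{|n|\ge M/6}e_n$. We
have $|\ft{u^2}(n)|\le R^2$ for all $n$, and $|\ft{u^2}(n)|\le2Ry_M$ for
$|n|\ge M/3$. On the shell, two of the frequencies are at least $M/3$ in
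modulus.

We bound one factor in $\ell^\infty$, namely $\ft{u^2}$ in the case of
$\cN\Ld_4(m)$, and apply the Cauchy-Schwarz inequality in the other three
variables. The shell then contributes $O(M^{-3/2}\om(M)x_M^2)$ to
$\Ld_4(m)$ and $O(M^{-1/2}\om(M)x_My_M)$ to $\cN\Ld_4(m)$. To sum over
$M$, use $\om(M)y_M^2\les E_\om$ and
$\om(M)x_M^2\les M^{1/2}E_{\wt\om}$.
\end{proof}

\section{Modified energies}

In this section, we compute the drift of the weighted energies and deduce
upper bounds on the Sobolev norms.

\subsection{The energy identity}

For a profile $\kk$ with kernel \eqref{K}, set
\[
\cQ_\kk(u)=\frac{160}{9\s^2}\sum_{a,b\ge1}K(a,b)e_ae_b.
\]
When $\kk=1$, Lemma \ref{LEM:K}-(ii) gives
\begin{equation}\label{Q1}
\cQ_1=\frac{160}{9\s^2}\Big[\Big(\sum_{n\ge1}e_n\Big)^2
-\frac14\sum_{n\ge1}e_n^2\Big],\qquad
\frac{10}{3\s^2}\|u\|_{L^2}^4\le\cQ_1\le\frac{40}{9\s^2}\|u\|_{L^2}^4.
\end{equation}

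\begin{proposition}\label{PROP:E}
Let $\kk$ be a profile with weight $\phi$, and suppose that
$|\kk|\le\om$ for a majorant $\om$. There are real functionals
\[
\cE_\kk=E_\phi+\cC_\kk,\qquad\cD_\kk=\cQ_\kk+\cR_\kk,
\]
which depend linearly on $\kk$ and have the following properties.

\smallskip\noindent
\textup{(i)} On $B_R$, we have $|\cC_\kk|+|\cD_\kk|\les E_\om$ and
$|\cR_\kk|\les(E_\om E_{\wt\om})^{1/2}$. In particular,
\begin{equation}\label{Rbd}
|\cR_\kk(u)|\les\|\kk\|_{L^\infty}\|u\|_{H^{-1/4}}.
\end{equation}

\noindent
\textup{(ii)} Let $s\ge0$ be such that $|\phi(n)|+\om(n)=O(|n|^{2s})$,
and let $u_0\in H^s$. Then
\begin{equation}\label{mart}
M_\kk(t)=\cE_\kk(u(t))-\cE_\kk(u_0)-\int_0^t\cD_\kk(u(t'))\,dt'
\end{equation}
is a continuous local martingale.

\smallskip\noindent
\textup{(iii)} If $u_0\in H^2\cap B_R$, then
$dM_1=(\cS(u)+O(1))\,dW$, where
\begin{equation}\label{S}
\cS(u)=\frac{10}{9\s}\Ld_3(n_1^2+n_2^2+n_3^2)
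=-\frac{10}{3\s}\int_\T u^2\dx^2u\,dx.
\end{equation}
\end{proposition}

\begin{proof}
Assume first that $u_0$ is smooth. Since $\Om_2=0$ on $\Gamma_2$,
\eqref{ito} gives
\[
dE_\phi=-2i\Ld_3(f(n_1))\,dt=-\tfrac{2i}9\Ld_3(\Om_3g)\,dt.
\]
Set $m_3=-\frac{2i}9\Om_3g/\ld(\Om_3)$. Then the drift of
$E_\phi+\Ld_3(m_3)$ is $\cN\Ld_3(m_3)=\Ld_4(q)$. Here $q=0$ if
$n_1+n_2=0$. Otherwise, with $n=-n_1-n_2$, we have by \eqref{ld}
\begin{equation}\label{q}
q=3in\,m_3(n_1,n_2,n)
=\frac4{9\s^2}\,\frac{g(n_1,n_2,n)}{n_1n_2}
\Big(1+O\big(|n_1n_2n|^{-1}\big)\Big).
\end{equation}
Next, set $m_4=\ind_{\{\Om_4\ne0\}}q/\ld(\Om_4)$ and
\[
\cC_\kk=\Ld_3(m_3)+\Ld_4(m_4),\qquad
\cD_\kk=\Ld_4(\ind_{\{\Om_4=0\}}q)+\cN\Ld_4(m_4).
\]
Each symbol satisfies $m(-\bar n)=\overline{m(\bar n)}$, so these
functionals are real. By \eqref{ito},
\begin{equation}\label{dM}
dM_\kk=\s\big[\Ld_3(i\Om_3m_3)+\Ld_4(i\Om_4m_4)\big]dW.
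\end{equation}

\noindent
(i) Lemmas \ref{LEM:K}-(i) and \ref{LEM:multi}-(ii) give
\[
|m_3|\les\frac{\om(n_{\max})}{n_{\min}},\qquad
|q|\les\frac{n_{\max}\,\om(n_{\max})}{n_{\min}},\qquad
|m_4|\les\frac{\om(n_{\max})}{n_{\max}|\Om_4|}.
\]
Hence Lemma \ref{LEM:multi} controls $\cC_\kk$ and $\cN\Ld_4(m_4)$.

It remains to compute the resonant sum. If $\Om_4=0$ and $n_1+n_2\ne0$,
then $(n_3,n_4)$ is a permutation of $(-n_1,-n_2)$. The leading term of
\eqref{q} therefore contributes
\[
\frac4{9\s^2}\sum_{\substack{n_1,n_2\in\Z^*\\n_1+n_2\ne0}}
(2-\ind_{\{n_1=n_2\}})\frac{g(n_1,n_2,-n_1-n_2)}{n_1n_2}e_{n_1}e_{n_2}.
\]
Summing over the signs of $n_1$ and $n_2$, we see that this equals
$\cQ_\kk$. Moreover, $|\cQ_\kk|\les E_\om$ by Lemma \ref{LEM:K}-(ii). On
the resonant set we have $|n_1n_2n|\ges n_{\max}^2$. The error in
\eqref{q} is thus $O(\om(n_{\max})/n_{\max})$, and it contributes
$O(E_{\wt\om})$. Since $E_{\wt\om}\le E_\om$, this proves (i).

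\smallskip\noindent
(ii) The homogeneous parts of $\cE_\kk$ and $\cD_\kk$ are polynomials
that are bounded on the unit ball of $H^s$, so they are continuous on
$H^s$. Approximate $u_0$ in $H^s$ by smooth data. By Theorem
\ref{THM:old}, $M_\kk$ is then an almost sure locally uniform limit of
continuous local martingales. Hence it is a continuous local martingale.

\smallskip\noindent
(iii) For $\kk=1$ we have $g=\frac52(n_1^2+n_2^2+n_3^2)$. By \eqref{ld},
$i\s\Om_3m_3=\frac4{9\s}g+O(n_{\min}^{-1})$, and Lemma
\ref{LEM:multi}-(i) applies to the error. Furthermore,
$|\Om_4m_4|\les n_{\max}^{-1}$. We apply Young's inequality on each
dyadic shell, with the two factors of lowest frequency in $\ell^1$. This
gives $|\Ld_4(\Om_4m_4)|\les\sum_Mx_M^2\les1$. The integrand in
\eqref{dM} is thus $\cS+O(1)$. It is continuous on $H^2$, so \eqref{dM}
extends to $u_0\in H^2$.
\end{proof}

\begin{corollary}\label{COR:coer}
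Let $\om$ be a majorant and $0<r\le\|u\|_{L^2}\le R$. Then
$\cD_\om(u)\ge cE_\om(u)-C\om(1)$, where $c,C>0$ depend only on
$\beta,\s,r,R,D$.
\end{corollary}

\begin{proof}
Lemma \ref{LEM:K}-(iii) gives $\cQ_\om\ges r^2E_\om$. For every $j\ge1$
we have $E_{\wt\om}\le2^{-j/2}E_\om+D^j\om(1)R^2$. Take $j$ large and use
the bound on $\cR_\om$.
\end{proof}

\begin{lemma}\label{LEM:dyn}
Let $\kk$ be a bounded profile with weight $\phi$.

\smallskip\noindent
\textup{(i)} If $\phi$ is bounded and $u_0\in L^2$, then $M_\kk$ is a
martingale.

\smallskip\noindent
\textup{(ii)} If $u_0\in H^2$, then $\E M_\kk(t)=0$ for all $t\ge0$.

\smallskip\noindent
\textup{(iii)} If $\mu$ is an invariant probability measure on $B_R$,
then $\int\cD_\kk\,d\mu=0$.
\end{lemma}

\begin{proof}
If $\phi$ is bounded, then $\cE_\kk$ and $\cD_\kk$ are bounded on $B_R$,
and all three claims follow from Proposition \ref{PROP:E}.

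In general, let $\kk^L$ be the profile of the weight
$\phi\,\chi(\cdot/L)$. Since
$|f^{(j)}(\xi)|\les\|\kk\|_{L^\infty}|\xi|^{5-j}$ for $j\le5$, the
profiles $\kk^L$ are bounded uniformly in $L$. Each value of the symbols
is eventually constant as $L\to\infty$. By the absolute convergence in
Lemma \ref{LEM:multi}, $\cC_{\kk^L}\to\cC_\kk$ and
$\cD_{\kk^L}\to\cD_\kk$ pointwise and boundedly on $B_R$. This proves
(iii). For $\kk=1$, monotone convergence gives (ii) and shows that
$\E\|u(t)\|_{H^2}^2<\infty$. Dominated convergence then gives (ii) for
every bounded $\kk$.
\end{proof}

\subsection{Upper bounds}

For $N\ge1$, the weight $1-\chi(\cdot/N)$ is bounded and its profile is
$O(N^{-4})$. We combine Lemma \ref{LEM:dyn}-(i) with the conservation of
the $L^2$-norm. For $u_0\in B_R$ and bounded stopping times
$\tau'\le\tau$, we obtain
\begin{equation}\label{flux}
\big|\E E_{\chi(\cdot/N)}(u(\tau))-\E E_{\chi(\cdot/N)}(u(\tau'))\big|
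\les N^{-4}\big(1+\E[\tau-\tau']\big).
\end{equation}
In particular, if $\tau\le T$ and $T\ge1$, then
\begin{equation}\label{tail}
\E\|\bP_{>2N}u(\tau)\|_{L^2}^2\le\|\bP_{>N}u_0\|_{L^2}^2+CTN^{-4}.
\end{equation}

\begin{lemma}\label{LEM:up}
Let $s\ge0$, $u_0\in H^s$, and $T\ge1$. Then
$\E\|u(\tau)\|_{H^s}^2\le C(u_0)T^{s/2}$ for every stopping time
$\tau\le T$.
\end{lemma}

\begin{proof}
The case $s=0$ is the conservation law. For $0<s<2$, multiply
\eqref{tail} by $N^{2s}$ and sum over dyadic $N\ge T^{1/4}$. The
remaining frequencies contribute $O(T^{s/2})$ by the conservation law.

For $s\ge2$, the profile of $|\xi|^{2s}$ is a positive multiple of
$|\xi|^{2s-4}$, which is a majorant. For this profile,
\[
|\cC_\kk|+|\cD_\kk|\le C\|u\|_{H^{s-2}}^2\le\tfrac12\|u\|_{H^s}^2+C.
\]
By localizing $M_\kk$ and applying Fatou's lemma, we get
\[
\E\|u(\tau)\|_{H^s}^2\les1+\|u_0\|_{H^s}^2
+\int_0^T\E\|u(t)\|_{H^{s-2}}^2dt.
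\]
The claim follows by induction on the integer part of $s/2$.
\end{proof}

\section{Energy cascade}

To use the positivity of $\cQ_1$, we must show that the error
\eqref{Rbd} is small on average in time. We deduce this from a
classification of the invariant measures.

\subsection{Invariant measures}

\begin{proposition}\label{PROP:inv}
The only invariant probability measure on $L^2$ is $\delta_0$.
\end{proposition}

\begin{proof}
Suppose that there is another one. We condition it on an invariant set
$\{r\le\|u\|_{L^2}\le R\}$ of positive measure, with $r>0$. This gives an
invariant probability measure $\mu$ on that set. In this proof, constants
may depend on $r$. For $N\ge1$, let
\[
k(x)=\frac{x^6}{1+x^6},\qquad\om_N(\xi)=k(\xi/N).
\]
These are bounded majorants with $D=64$. By Corollary \ref{COR:coer},
\begin{equation}\label{coN}
\cD_{\om_N}\ge cE_{\om_N}-CN^{-6}.
\end{equation}

\smallskip\noindent
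$\bullet$ \textbf{Step 1:} regularity of $\mu$.
By Lemma \ref{LEM:dyn}-(iii) and \eqref{coN}, we have
$\int N^6E_{\om_N}d\mu\les1$. Since $N^6\om_N(n)$ increases to $n^6$ as
$N\to\infty$,
\begin{equation}\label{H3}
\int\|u\|_{H^3}^2d\mu<\infty.
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 2:} $\mu$ is carried by a bounded subset of
$H^2$.
Let $u_0\in H^3$ with $r\le\|u_0\|_{L^2}\le R$, and let $\kk_N=N\om_N$.
By Lemma \ref{LEM:dyn}-(ii),
\[
Y(t,N):=\E\,\cE_{\kk_N}(u(t))
=\cE_{\kk_N}(u_0)+\int_0^t\E\,\cD_{\kk_N}(u(t'))\,dt'.
\]
The map $N\mapsto\kk_N$ is $C^1$ with values in $L^\infty(\R)$, so $Y$ is
$C^1$. From \eqref{coN},
\begin{equation}\label{Yt}
\dt Y\ge cN\,\E E_{\om_N}(u(t))-CN^{-5}.
\end{equation}

Next, $\partial_N\kk_N=\wt k(\cdot/N)$, where $\wt k=k-xk'=k(6k-5)$. Note
that $|\wt k|\le5k$ and that $\wt k(x)\to1$ as $|x|\to\infty$. By
\eqref{weight}, there is an absolute constant $x_0$ such that the weight
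of $\partial_N\kk_N$ is positive for $|\xi|\ge x_0N$. For $|\xi|\le x_0N$
this weight is at least $-5x_0^4N^4\om_N(\xi)$. We also have
$|\cC_{\partial_N\kk_N}|\les E_{\om_N}$. Therefore
\begin{equation}\label{YN}
\partial_NY\ge-CN^4\,\E E_{\om_N}(u(t)).
\end{equation}

Take $N(t)=(1+\eps t)^{1/4}$, so that $N'=\eps N^{-3}/4$. For a fixed
small $\eps>0$, \eqref{Yt} and \eqref{YN} give
\[
\frac d{dt}Y(t,N(t))\ge-C(1+\eps t)^{-5/4}.
\]
Hence $Y(0,1)\le Y(t,N(t))+C$ for all $t\ge0$. The weight of $\kk_1$ is
comparable to $n^4$ on $\Z^*$, so $Y(0,1)\ge c\|u_0\|_{H^2}^2-C$. Since
$k(x)\le x^2$, we also have $Y(t,N)\les N^{-1}\E\|u(t)\|_{H^3}^2$. Thus
there is $C_0$, independent of $u_0$ and $t$, such that
\[
\big(\|u_0\|_{H^2}^2-C_0\big)_+\les N(t)^{-1}\E\|u(t)\|_{H^3}^2.
\]
We integrate in $u_0$ against $\mu$, use the invariance and \eqref{H3},
and let $t\to\infty$. This shows that $\|u\|_{H^2}^2\le C_0$ for
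$\mu$-almost every $u$.

\smallskip\noindent
$\bullet$ \textbf{Step 3:} the dispersionless limit.
By Step 2 and the invariance, there is $u_0\ne0$ such that, almost
surely, $\|u(t)\|_{H^2}^2\le C_0$ for all rational $t\ge0$. By
continuity, this holds for all $t\ge0$. For each integer $j\ge1$, the
event $\{\sup_{t\le j}|w(t)|\le1/j\}$ has positive probability. We can
therefore choose paths $w_j$ that tend to $0$ locally uniformly and whose
solutions $u_j$, with datum $u_0$, satisfy $\|u_j(t)\|_{H^2}^2\le C_0$
for all $t\ge0$.

By \eqref{mild}, the functions $\uu_j$ are uniformly Lipschitz with
values in $H^1$. Along a subsequence, $\uu_j$ and $u_j$ converge to the
same limit $v$ in $C([0,T];H^{7/4})$ for every $T$. Passing to the limit
in \eqref{mild}, we find that $v$ is a $C^1$ solution of
$\dt v=\dx v^2$ on $\R_+\times\T$ with $v(0)=u_0$. It satisfies
$v(t,x-2tu_0(x))=u_0(x)$. Since $u_0$ is periodic and not constant, two
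characteristics carrying different values meet at a positive time. This
is a contradiction.
\end{proof}

\begin{corollary}\label{COR:erg}
For every $R>0$,
\[
\zeta_R(T):=\sup_{u_0\in B_R}\frac1T\int_0^T\E\|u(t)\|_{H^{-1/4}}dt
\longrightarrow0\qquad\text{as }T\to\infty.
\]
\end{corollary}

\begin{proof}
Take $T_j\to\infty$ and data $u_{0,j}\in B_R$. Let $\mu_j$ be the average
over $[0,T_j]$ of the laws of the corresponding solution. Since $B_R$ is
compact and the process is Feller, the Krylov-Bogoliubov argument shows
that every limit point of $(\mu_j)$ is invariant. By Proposition
\ref{PROP:inv}, $\mu_j\to\delta_0$. Finally, $\|\cdot\|_{H^{-1/4}}$ is
continuous on $B_R$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:main} (i)-(ii)}

We now show that no part of the mass stays below the scale $t^{1/4}$.

\begin{proposition}\label{PROP:low}
For every $R>0$,
\[
\lim_{\eps\to0}\ \limsup_{t\to\infty}\ \sup_{u_0\in B_R}
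\E\|\bP_{\le\eps t^{1/4}}u(t)\|_{L^2}^2=0.
\]
\end{proposition}

\begin{proof}
Write $\Theta_N(t)=\E E_{\chi(\cdot/N)}(u(t))$. This quantity lies in
$[0,R^2]$ and is non-decreasing in $N$. Fix an integer $A\ge4$, and let
$t$ be large in terms of $A$. The constants below do not depend on $A$.
By the pigeonhole principle, there is $N=A^{-2j}t^{1/4}$ with
$1\le j\le A^2$ such that
\begin{equation}\label{gap}
\Theta_{AN}(t)-\Theta_{N/A}(t)\le R^2A^{-2}.
\end{equation}
Set $T=N^4/A$, so that $1\le T\le t$. For $t'\in[t-T,t]$, \eqref{flux}
and \eqref{gap} give
\begin{equation}\label{gap2}
\Theta_{AN}(t')-\Theta_{N/4}(t')\les A^{-1},\qquad
\Theta_{N/4}(t')\ge\Theta_{N/A}(t)-CA^{-1}.
\end{equation}

Consider the bounded weight $\phi=\xi^4\chi(\xi/N)$. Its profile $\kk$ is
bounded uniformly in $N$, equals $1$ on $[-N,N]$, and vanishes outside
$[-2N,2N]$. By Lemma \ref{LEM:K}-(ii), we have $K(a,b)\ge\frac34$ for
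$a,b\le N/2$, and $|K(a,b)|\les\min(1,N/\max(a,b))$ for all $a,b$. Hence
\[
\cQ_\kk(u)\ge c\|\bP_{\le N/2}u\|_{L^2}^4
-C\sum_{N/2<|n|\le AN}e_n-CA^{-1}.
\]
By \eqref{gap2} and Jensen's inequality,
\[
\E\,\cQ_\kk(u(t'))\ge c\,\Theta_{N/A}(t)^2-CA^{-1}
\qquad\text{for }t'\in[t-T,t].
\]
We integrate over $[t-T,t]$ and use Lemma \ref{LEM:dyn}-(i), the bound
\eqref{Rbd}, and the Markov property. Since $E_\phi\ge0$ and
$\cC_\kk=O(1)$, we obtain
\[
\E E_\phi(u(t))\ge
T\big(c\,\Theta_{N/A}(t)^2-CA^{-1}-C\zeta_R(T)\big)-C.
\]

On the other hand,
$\phi(n)\le16N^4\big[A^{-4}+\chi(\frac n{AN})-\chi(\frac{An}N)\big]$. By
\eqref{gap}, this gives $\E E_\phi(u(t))\les N^4A^{-2}=T/A$. Comparing
the two bounds, we find
\[
\Theta_{N/A}(t)^2\les A^{-1}+\zeta_R(T)+T^{-1}.
\]
Here $N/A\ge A^{-2A^2-1}t^{1/4}$ and $T\ge A^{-8A^2-1}t$, whatever $u_0$
is. We let $t\to\infty$, apply Corollary \ref{COR:erg}, and then let
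$A\to\infty$.
\end{proof}

The limit \eqref{casc} follows from Proposition \ref{PROP:low} and from
\eqref{tail} with $2N=At^{1/4}$. Together with Proposition
\ref{PROP:inv}, this proves Part (i).

The upper bound in Part (ii) is Lemma \ref{LEM:up}. The lower bound
follows from \eqref{casc} for large $t$, and from
$\|u(t)\|_{H^s}\ge\|u_0\|_{L^2}$ for bounded $t$. Finally, Lemma
\ref{LEM:dyn}-(ii) and \eqref{Rbd} give
\[
\E\|u(t)\|_{H^2}^2=\|u_0\|_{H^2}^2+\int_0^t\E\,\cQ_1(u(t'))\,dt'
+O\big(1+t\zeta_R(t)\big).
\]
By \eqref{Q1} and Corollary \ref{COR:erg}, this implies \eqref{H2law}.
\qed

\section{Almost sure growth}

In this section we fix $R>0$ and consider solutions with
$\|u_0\|_{L^2}=R$. We write $\cE,\cD,\cQ,\cR$ for the functionals with
$\kk=1$. By Proposition \ref{PROP:E},
\begin{equation}\label{sde}
\cE=\|u\|_{H^2}^2+O(1),\qquad
d\cE=(\cQ+\cR)\,dt+(\cS+O(1))\,dW,\qquad|\cQ|+|\cR|\les1.
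\end{equation}
Our aim is to show that a solution with a large $H^2$-norm is unlikely
ever to have a much smaller one.

\subsection{The variance estimate}

In the next lemma it is essential that $\frac{35}{18}<2$.

\begin{lemma}\label{LEM:var}
For every $u\in H^2$,
\[
\frac1{2\pi}\int_0^{2\pi}\cS(e^{-y\dx^3}u)^2dy
\le\frac{35}{18}\|u\|_{H^2}^2\,\cQ(u).
\]
\end{lemma}

\begin{proof}
All indices in this proof are positive. For an integer $m\ge1$, let
\[
\mathcal T_m=\{(a,b):1\le b\le a,\ ab(a+b)=m\}.
\]
Put $\eta_{a,b}=1$ if $b<a$, and $\eta_{a,a}=\frac12$. Define
\[
Z_m=\sum_{(a,b)\in\mathcal T_m}\eta_{a,b}(a^2+ab+b^2)\,
\ft u(a)\ft u(b)\overline{\ft u(a+b)}.
\]
The triple $(a,b,-a-b)$ has $6\eta_{a,b}$ distinct permutations, and the
sum of its squares is $2(a^2+ab+b^2)$. Hence \eqref{S} gives
$\cS(e^{-y\dx^3}u)=\frac{80}{3\s}\operatorname{Re}\sum_me^{-3imy}Z_m$,
and so
\begin{equation}\label{pars}
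\frac1{2\pi}\int_0^{2\pi}\cS(e^{-y\dx^3}u)^2dy
=\frac{3200}{9\s^2}\sum_m|Z_m|^2.
\end{equation}
By the Cauchy-Schwarz inequality,
\[
|Z_m|^2\le\Big(\sum_{(a',b')\in\mathcal T_m}\eta_{a',b'}e_{b'}\Big)
\Big(\sum_{(a,b)\in\mathcal T_m}\eta_{a,b}(a^2+ab+b^2)^2e_ae_{a+b}\Big).
\]
Let $(a,b)$ and $(a',b')$ belong to $\mathcal T_m$, and let $n=a+b$. Then
$2b'^3\le m\le n^3/4$. Thus $b'\le n/2$, and equality forces $a'=b'$.
Moreover, $m$ and $b'$ determine $a'$. The first factor above is
therefore at most
\[
J_n=\sum_{k<n/2}e_k+\tfrac12e_{n/2},
\]
where $e_{n/2}=0$ for odd $n$. It follows that
\begin{equation}\label{Z1}
\sum_m|Z_m|^2\le\sum_n\sum_{n/2\le a<n}
\eta_{a,n-a}J_n(n^2-na+a^2)^2e_ae_n.
\end{equation}

For $\frac12\le r\le1$ we have
\[
8+7r^4-15(1-r+r^2)^2=(1-r)(2r-1)(4r^2-9r+7)\ge0.
\]
Hence $(n^2-na+a^2)^2\le\frac8{15}n^4+\frac7{15}a^4$ in \eqref{Z1}. Let
$F_n=\sum_{k<n}e_k$ and $G_n=\sum_{k>n}e_k$. For fixed $n$,
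\[
J_n\sum_{n/2\le a<n}\eta_{a,n-a}e_a=J_n(F_n-J_n)\le\tfrac14F_n^2.
\]
For fixed $a$ and $a<n\le2a$, we have
$\eta_{a,n-a}J_n\le F_a+\frac14e_a$. We use the first bound for the term
with $n^4$ and the second for the term with $a^4$. This gives
\begin{equation}\label{Z2}
\sum_m|Z_m|^2\le\sum_nn^4e_n
\Big[\frac2{15}F_n^2+\frac7{15}F_nG_n+\frac7{60}e_nG_n\Big].
\end{equation}

Let $Q=(\sum_ke_k)^2-\frac14\sum_ke_k^2$, so that
$\cQ=\frac{160}{9\s^2}Q$. For every $n$,
\[
Q\ge(F_n+e_n+G_n)^2-\tfrac14(F_n^2+e_n^2+G_n^2)
\ge\tfrac34F_n^2+\tfrac34G_n^2+2F_nG_n+2e_nG_n.
\]
Thus $\frac7{36}Q$ exceeds the bracket in \eqref{Z2} by at least
\[
\tfrac1{80}F_n^2-\tfrac7{90}F_nG_n+\tfrac7{48}G_n^2.
\]
This form is non-negative, because $\frac{49}{8100}<\frac7{960}$. We
conclude that $\sum_m|Z_m|^2\le\frac7{72}\|u\|_{H^2}^2Q$. The lemma now
follows from \eqref{pars}, since $20\cdot\frac7{72}=\frac{35}{18}$.
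\end{proof}

\subsection{Comparison with the linear flow}

For $u_0\in H^2$ with $\|u_0\|_{L^2}=R$, we write
\[
h=\|u_0\|_{H^2}^2,\qquad v(t)=U^w(t)u_0,\qquad z=u-v.
\]
Part (ii) of the next lemma is a version of Bourgain's $L^4$ estimate
\cite{Bo93}.

\begin{lemma}\label{LEM:lin}
Let $L\ge1$.

\smallskip\noindent
\textup{(i)}
$\E\int_0^L\cS(v)^2dt\le\frac{35}{18}(L+C)\,h\,\cQ(u_0)$.

\smallskip\noindent
\textup{(ii)}
$\E\int_0^L\big(\|u\|_{L^4}^4+\|v\|_{L^4}^4
+h^{-2}\|\dx^2v\|_{L^4}^4\big)dt\les L$.

\smallskip\noindent
\textup{(iii)} Let $\tau\le L$ be a stopping time such that
$\|z\|_{H^2}^2\le h$ on $[0,\tau]$. Then
\[
\E\|z(\tau)\|_{L^2}^2\les L\|u_0\|_{H^{-1}},\qquad
\E\|z(\tau)\|_{H^2}^2\les Lh^{3/4}.
\]
\end{lemma}

\begin{proof}
(i) We have $\cS(v(t))^2=\Psi(w(t))$ for a continuous $2\pi$-periodic
function $\Psi\ge0$. Since $|\ft\Psi(j)|\le\ft\Psi(0)$ and
$|\E e^{ijw(t)}|=e^{-\s^2j^2t/2}$, we get
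$\E\int_0^L\Psi(w(t))\,dt\le(L+C)\ft\Psi(0)$. Now apply Lemma
\ref{LEM:var}.

\smallskip\noindent
(ii) We have $\|u\|_{L^4}^4=\Ld_4(1)$, and the part of this sum with
$\Om_4=0$ is at most $3R^4$. Let $m=\ind_{\{\Om_4\ne0\}}/\ld(\Om_4)$. By
Lemma \ref{LEM:multi}-(ii) and (iii), with a constant majorant, both
$\Ld_4(m)$ and $\cN\Ld_4(m)$ are $O(1)$. We use \eqref{ito}, extended to
$u_0\in H^2$ as in Proposition \ref{PROP:E}. It shows that
$\int_0^t\|u\|_{L^4}^4dt'$ equals $O(1+t)$ plus a local martingale
starting at $0$. Localization and monotone convergence give the bound for
$u$.

The same argument, without the term $\cN\Ld_4(m)$, gives
$\E\int_0^L\|U^w(t)\psi\|_{L^4}^4dt\les L\|\psi\|_{L^2}^4$ for smooth
$\psi$. By Fatou's lemma this holds for all $\psi\in L^2$. Take
$\psi=u_0$ and $\psi=\dx^2u_0$.

\smallskip\noindent
(iii) Let $s\in\{0,2\}$. The process $\langle u,v\rangle_{H^s}$ has time
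derivative
$-\sum_{\Gamma_3}in_1|n_1|^{2s}\ft v(n_1)\ft u(n_2)\ft u(n_3)$. Set
\begin{align*}
V_1&=-\sum_{\Gamma_3}\frac{in_1|n_1|^{2s}}{\ld(\Om_3)}
\ft v(n_1)\ft u(n_2)\ft u(n_3),\\
V_2&=2\sum_{\Gamma_3}\frac{n_1n_2|n_1|^{2s}}{\ld(\Om_3)}
\ft v(n_1)\ft{u^2}(n_2)\ft u(n_3).
\end{align*}
On $\Gamma_3$ we have
$|n_1|^s\big(|\ft u(n_2)|+|\ft{u^2}(n_2)|\big)|\ft u(n_3)|\les\|u\|_{H^s}$.
For fixed $n_1$, the sum of $|n_2|^{-1}|n_3|^{-2}$ over $n_2+n_3=-n_1$ is
$O(|n_1|^{-1})$. Therefore
\[
|V_1|+|V_2|\les\|u\|_{H^s}\sum_{n\in\Z^*}|n|^{s-2}|\ft v(n)|
\les\|u\|_{H^s}\|u_0\|_{H^{s-1}}.
\]
As in \eqref{ito} and Proposition \ref{PROP:E}-(ii), the process
$\langle u,v\rangle_{H^s}+V_1-\int_0^tV_2\,dt'$ is a local martingale. It
is bounded on $[0,\tau]$, where $\|u\|_{H^s}\le2\|u_0\|_{H^s}$. Hence
\[
\E\langle u(\tau),v(\tau)\rangle_{H^s}
=\|u_0\|_{H^s}^2+O\big(L\|u_0\|_{H^s}\|u_0\|_{H^{s-1}}\big).
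\]
We also have $\|v(\tau)\|_{H^s}=\|u_0\|_{H^s}$ and
$\|u(\tau)\|_{L^2}=R$, while \eqref{sde} gives
$\E\|u(\tau)\|_{H^2}^2=h+O(L)$. To conclude, expand $\|u-v\|_{H^s}^2$ and
use $\|u_0\|_{H^1}\les h^{1/4}$ and $h\ge R^2$.
\end{proof}

\begin{proposition}\label{PROP:trans}
There are $C,\ell_0>0$ such that, for every $u_0\in H^2$ with
$\|u_0\|_{L^2}=R$ and every $\ell\ge\ell_0$,
\[
\PP\Big(\inf_{t\ge0}\|u(t)\|_{H^2}<\ell\Big)
\le C\Big(\frac\ell{\|u_0\|_{H^2}}\Big)^{1/50}.
\]
\end{proposition}

\begin{proof}
Let $\eps\in(0,\frac12)$ be a small constant, to be chosen in terms of
$\beta,\s,R$. The constants denoted by $C$ or implicit in $\les$ in Steps
1 and 2 do not depend on $\eps$.

\smallskip\noindent
$\bullet$ \textbf{Step 1:} a bounded correction.
Let $p(u)=\|u\|_{H^{-1/4}}$. The function $\int_0^1P_tp\,dt$ is
continuous on the compact space $B_R$ and is positive away from $0$. It
therefore has a lower bound $c_\eps>0$ on $\{p\ge\eps^4\}$. Set
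$A=(\eps c_\eps)^{-1}$. By Corollary \ref{COR:erg}, we can choose $T$
such that $A\zeta_R(T)\le\eps$. Define
\[
\Phi=\int_0^T\Big(1-\frac tT\Big)P_tp\,dt,\qquad
\bar p=\frac1T\int_0^TP_tp\,dt,\qquad X=\cE-A\Phi.
\]
Direct differentiation gives $\frac d{dt}P_t\Phi=P_t(\bar p-p)$. Thus
$\Phi(u(t))-\int_0^t(\bar p-p)(u)\,dt'$ is a continuous martingale.
Consequently $X=\|u\|_{H^2}^2+O_\eps(1)$, and the drift of $X(u(t))$ is
\begin{equation}\label{driftX}
\cQ+\cR+Ap-A\bar p\ge\cQ+\cR+Ap-\eps.
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 2:} a one-step inequality.
Assume that $h=\|u_0\|_{H^2}^2$ is large in terms of $\eps$. We construct
a bounded stopping time $\tau$ such that $\PP(\tau\ge1)\ge\frac12$, such
that $\|z\|_{H^2}\le\eps h^{1/2}$ on $[0,\tau]$, and such that
$\Delta=X(u(\tau))-X(u_0)$ satisfies
\begin{equation}\label{step}
\E\Delta\ge\frac{51}{50}\cdot\frac{\E\Delta^2}{2h}.
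\end{equation}
For $\tau\le1/\eps$, \eqref{sde} and It\^o's isometry give
\begin{equation}\label{iso}
(\E\Delta^2)^{1/2}\le\Big(\E\int_0^\tau\cS(u)^2dt\Big)^{1/2}+O_\eps(1).
\end{equation}

\smallskip\noindent
\textbf{Case 1:} $p(u_0)\le\eps^4$.
Let $L=1/\eps$. Let $\tau$ be the minimum of $L$ and the first time at
which $\|z\|_{L^2}=\eps$ or $\|z\|_{H^2}=\eps h^{1/2}$. By Lemma
\ref{LEM:lin}-(iii) and Chebyshev's inequality,
\[
\PP(\tau<L)\les\eps^{-3}(\eps^4+h^{-1/4})\les\eps.
\]
On $[0,\tau]$ we have $p(u)\le2\eps$, so $|\cR(u)|\les\eps$ by
\eqref{Rbd}. Since $\cQ(v)=\cQ(u_0)$, we also have
$|\cQ(u)-\cQ(u_0)|\les\eps$ there. Thus \eqref{driftX} gives
\begin{equation}\label{mean}
\E\Delta\ge L\big(\cQ(u_0)-C\eps\big).
\end{equation}
Next, $u^2\dx^2u-v^2\dx^2v=u^2\dx^2z+z(u+v)\dx^2v$. Hence
\[
|\cS(u)-\cS(v)|\les\|z\|_{H^2}\|u\|_{L^4}^2
+\|z\|_{L^2}\|u+v\|_{L^4}\|\dx^2v\|_{L^4}.
\]
By Lemma \ref{LEM:lin}-(ii),
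$\E\int_0^\tau|\cS(u)-\cS(v)|^2dt\les\eps^2Lh$. We insert this and Lemma
\ref{LEM:lin}-(i) into \eqref{iso}. For large $h$, we obtain
\begin{equation}\label{second}
\frac{\E\Delta^2}{2h}\le L\Big(\frac{35}{36}\cQ(u_0)+C\eps\Big).
\end{equation}
Since $\cQ(u_0)\ge\frac{10}{3\s^2}R^4$ and $\frac{36}{35}>\frac{51}{50}$,
the bounds \eqref{mean} and \eqref{second} imply \eqref{step} for small
$\eps$.

\smallskip\noindent
\textbf{Case 2:} $p(u_0)>\eps^4$.
Let $\tau$ be the minimum of $1$ and the first time at which
$\|z\|_{H^2}=\eps h^{1/2}$. Then $\PP(\tau<1)\les\eps^{-2}h^{-1/4}$. For
large $h$, it follows that
\[
\E\int_0^\tau p(u)\,dt\ge c_\eps-R\,\PP(\tau<1)\ge\tfrac12c_\eps.
\]
By \eqref{driftX}, $\E\Delta\ge\frac1{2\eps}-C$. On the other hand,
$|\cS(u)|\les h^{1/2}\|u\|_{L^4}^2$ on $[0,\tau]$. So \eqref{iso} and
Lemma \ref{LEM:lin}-(ii) give $\E\Delta^2\le Ch$ for large $h$. Again
\eqref{step} holds for small $\eps$.

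\smallskip
In both cases, $X(u_0)=h+O_\eps(1)$ and $|\Delta|\le4\eps h$. Let
$\ta=\frac1{100}$. By Taylor's formula,
\[
X(u(\tau))^{-\ta}\le X(u_0)^{-\ta}-\ta X(u_0)^{-\ta-1}
\Big[\Delta-(1+\ta)(1+C\eps)\frac{\Delta^2}{2h}\Big].
\]
We fix $\eps$ so small that, in addition,
$(1+\ta)(1+C\eps)\le\frac{51}{50}$. Then \eqref{step} yields
\begin{equation}\label{super}
\E\,X(u(\tau))^{-\ta}\le X(u_0)^{-\ta}.
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 3:} iteration.
Choose $\ell_0$ so large that Step 2 applies, and that $X$ is comparable
to the squared $H^2$-norm, at every state whose $H^2$-norm is at least
$\ell_0$. We may assume that $\|u_0\|_{H^2}>2\ell$. Let $\tau_0=0$, and
obtain $\tau_{k+1}-\tau_k$ by applying Step 2 to the solution restarted
at time $\tau_k$. We stop at the first index $k_*$ for which
$\|u(\tau_{k_*})\|_{H^2}\le2\ell$.

During each step, the $H^2$-norm stays above $1-\eps$ times its value at
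the start of that step. In particular, it stays above $\ell$. By
\eqref{super} and the strong Markov property,
$X(u(\tau_{\min(k,k_*)}))^{-\ta}$ is a positive supermartingale in $k$.
Hence
\[
\PP(k_*<\infty)\les\big(\ell/\|u_0\|_{H^2}\big)^{2\ta}.
\]
Each step has length at least $1$ with conditional probability at least
$\frac12$. By the conditional Borel-Cantelli lemma, $\tau_k\to\infty$
almost surely on $\{k_*=\infty\}$. On this event we therefore have
$\|u(t)\|_{H^2}\ge\ell$ for all $t\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:main} (iii)}

Let $R=\|u_0\|_{L^2}$. Constants may now depend on $u_0$.

We start with the upper bound. Applying Lemma \ref{LEM:up} at a hitting
time, we get
\[
\PP\Big(\sup_{t\le2^j}\|u(t)\|_{H^{s_0}}\ge2^{js_0/4}j^{2/3}\Big)
\les j^{-4/3}.
\]
By the Borel-Cantelli lemma, almost surely,
\begin{equation}\label{asup}
\|u(t)\|_{H^{s_0}}\les t^{s_0/4}(\log t)^{2/3}
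\qquad\text{for all large }t.
\end{equation}
Interpolation with the conserved $L^2$-norm gives the upper bound for
$0<s\le s_0$.

We turn to the lower bound. By Proposition \ref{PROP:low} and Markov's
inequality, there are $c,t_0>0$ such that
\[
\PP\big(\|u(t)\|_{H^2}\ge ct^{1/2}\big)\ge\tfrac12
\]
for all $t\ge t_0$ and \emph{all} data in $H^2$ whose $L^2$-norm is $R$.
For large $j$, divide $[0,2^j]$ into $j$ equal intervals and apply the
Markov property on each of them. This shows that, with probability at
least $1-2^{-j}$, the $H^2$-norm reaches the level $c(2^j/j)^{1/2}$ by
time $2^j$.

We restart the solution at this hitting time and apply Proposition
\ref{PROP:trans} with $\ell=c(2^j/j)^{1/2}j^{-100}$. We obtain
\[
\PP\Big(\inf_{t\ge2^j}\|u(t)\|_{H^2}<c(2^j/j)^{1/2}j^{-100}\Big)
\le2^{-j}+Cj^{-2}.
\]
By the Borel-Cantelli lemma, almost surely,
\begin{equation}\label{aslow}
\|u(t)\|_{H^2}\ge t^{1/2}(\log t)^{-101}\qquad\text{for all large }t.
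\end{equation}
Finally, we have the interpolation inequalities
\begin{align*}
\|u\|_{H^2}&\le R^{1-\frac2s}\|u\|_{H^s}^{\frac2s}
&&\text{for }2\le s\le s_0,\\
\|u\|_{H^2}&\le\|u\|_{H^s}^{\frac{s_0-2}{s_0-s}}
\|u\|_{H^{s_0}}^{\frac{2-s}{s_0-s}}
&&\text{for }0<s<2.
\end{align*}
Together with \eqref{asup} and \eqref{aslow}, they give the lower bound
for all $0<s\le s_0$, with an exponent $A$ that depends only on $s_0$.
\qed

\end{document}
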